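\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}
\def\RP{\mathbb{RP}}
\def\Z{\mathcal Z}
\def\F{\mathcal F}
\def\L{\mathcal L}
\def\M{\mathcal M}
\def\eps{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\begin{document}

\title[Zoll families in every conformal class]{Zoll families of minimal hypersurfaces in every conformal class of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth Riemannian metric on $S^n$, $n\geq 3$, is conformal to one with a Zoll family of minimal hypersurfaces. The deformation theorem of Ambrozio, Marques and Neves for the round metric holds at the metrics we construct. The proof places the given conformal structure in a region of very small area, where minimal hypersurfaces are governed by mean curvature flow, and corrects the resulting error with the Nash--Moser theorem.
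\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A smooth family $\{\Sigma_\sigma\}_{\sigma\in\RP^n}$ of embedded $(n-1)$-spheres in $S^n$ is a \emph{Zoll family} if each tangent hyperplane of $S^n$ is tangent to exactly one of its members. The equators are the basic example. As in \cite{AMN}, let $\Z$ be the set of metrics for which some Zoll family consists of minimal hypersurfaces. The members of such a family have a common area, and $\Z'\subset\Z$ is defined by asking this area to be that of the unit sphere $S^{n-1}$. We show that membership in $\Z'$ puts no restriction on the conformal class.

\begin{thmA}
Let $g$ be any smooth Riemannian metric on $S^n$, $n\geq3$. There is a smooth function $\rho$ such that $e^{2\rho}g\in\Z'$.
\end{thmA}

For $n=2$ the statement follows from the uniformization theorem. In that dimension, Guillemin \cite{Gui} showed that each odd function is the derivative of a conformal deformation of the round metric $can$ inside $\Z'$. Ambrozio, Marques and Neves extended this to all dimensions, and to nonconformal variations \cite[Theorems A and E]{AMN}. Their construction was made equivariant by Ambrozio and Guajardo \cite{AG}; see also \cite{Lan}. All these metrics are close to $can$. Apart from them, the examples in $\Z$ known to us for $n\geq 3$ form a finite-dimensional family: the metrics with minimal equators \cite{AMN,Amb}.

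The deformation theorems of \cite{AMN} also have a version in every conformal class.

\begin{thmB}
The metric $g_*=e^{2\rho}g$ of Theorem A and its Zoll family can be chosen with the following property. Let
$$\mathcal K=\Big\{f\in C^\infty(S^n):\int_{\Sigma_\sigma}f\,dA_{g_*}=0\ \text{ for all }\sigma\Big\}.$$
Then $\mathcal K$ is infinite-dimensional, and there is a smooth map $\Psi$ from a neighborhood of $0$ in $\mathcal K$ to $\Z'\cap[g]$ with $\Psi(0)=g_*$ and $D\Psi(0)f=2fg_*$.

Likewise, on the space of symmetric two-tensors $h$ with $\int_{\Sigma_\sigma}tr_{\Sigma_\sigma}h\,dA_{g_*}=0$ for all $\sigma$, there is a smooth map $\Psi$ from a neighborhood of $0$ to $\Z'$ with $\Psi(0)=g_*$ and $D\Psi(0)h=h$.
\end{thmB}

For $can$ and the equators, $\mathcal K$ is the space of odd functions. By the characterization of $\Z$ in \cite{AMN2}, Theorem A implies that every conformal class of $S^3$ contains a metric whose four spherical area widths coincide. We claim no curvature bound for our metrics, and we do not prove that Theorem B holds at every metric of $\Z'$.

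The proof has three parts. First we build a rotationally symmetric metric with a Zoll family and one singular point, near which the area element decays extremely fast (Sections \ref{s.funnel} and \ref{s.model}). Next we replace a tiny neighborhood of that point by the given conformal structure, keeping the fast decay (Section \ref{s.hidden}). The minimal hypersurfaces that enter this region still form a smooth transitive family, and the region has almost no influence on the rest of the sphere (Section \ref{s.discs}). Finally we remove the remaining error by a conformal change away from the singular point (Sections \ref{s.funk}--\ref{s.proofs}).

The last part follows the scheme of \cite{Gui,AMN}: reduce to the area function on $\RP^n$ and invert the Funk transform through its normal operator. The link between steep weights and mean curvature flow is the one behind Ilmanen's elliptic regularization \cite{Ilm}. Other borrowed ideas are credited where they are used.

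\section{Hypersurfaces of revolution}\label{s.rev}

Put $m=n-1$. We identify $S^n$ minus two antipodal poles $p_\pm$ with the cylinder $\R\times S^m$, with metric $g_0=dt^2+can$. We call $t$ the \emph{level}; it tends to $-\infty$ at $p_-$. A metric $g$ and a function $w$, the \emph{weight}, determine the metric $e^{2w/m}g$, whose area element is $e^wdA_g$. Minimality always refers to this metric. On a minimal hypersurface $\Sigma$, the operator $\L=\Delta_\Sigma+\nabla^\Sigma w\cdot\nabla^\Sigma$ acts on ambient functions by $\L u=tr_\Sigma\nabla^2u+\langle\nabla w,\nabla u\rangle$.

An $n$-dimensional space of normal fields along a hypersurface is \emph{transitive} if none of its nonzero elements vanishes at a point together with its gradient. Given a family $\{\Sigma_\sigma\}$, let $V_\sigma$ be the space of its normal variation fields along $\Sigma_\sigma$. The Gauss map $(x,\sigma)\mapsto T_x\Sigma_\sigma$ is a local diffeomorphism exactly when every $V_\sigma$ is $n$-dimensional and transitive. Being proper, it is then a covering. So the family is Zoll if, in addition, one hyperplane has a single preimage.

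Let $g=g_0$, $w=w(t)$ and $\lambda=w'$. The round metric has $\lambda=-m\tanh t$. Fix an axis $e\in S^m$, with polar coordinates $(\theta,y)\in[0,\pi]\times S^{m-1}$. The hypersurface $\theta=\theta(t)$ is minimal if
\begin{equation}\label{profile}
\frac{p'}{1+p^2}+\lambda p=(m-1)\cot\theta,\qquad p=\theta'.
\end{equation}
The solution $\theta\equiv\pi/2$ is the \emph{meridian}. If $\lambda(a)>0$, there is a unique solution $\theta_a$ on an interval to the right of $a$ that closes up smoothly at $(a,e)$. We call it a \emph{leaf}, and the point $(a,e)$ its \emph{tip}. The same applies, with $t$ reversed, where $\lambda<0$.

We measure Jacobi fields by the displacement of $\theta$. If $Y$ is a spherical harmonic of degree $l$ on $S^{m-1}$, then $v(t)Y(y)$ is a Jacobi field when
\begin{equation}\label{modes}
(\varpi v')'=(l-1)(l+m-1)\frac{\varpi(1+p^2)}{\sin^2\theta}\,v,\qquad \varpi=\frac{e^w\sin^{m-1}\theta}{(1+p^2)^{3/2}}.
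\end{equation}
A field on the meridian is \emph{tempered} if it and its gradient are $O(e^{-w/4})$ as $t\to-\infty$. We say that $v$ is \emph{regular} at an end if the field is smooth at the tip or pole, or tempered at one of the singular ends considered below. In each case $\varpi v'\to0$ at that end.

\begin{lem}\label{sturm}
Let $v\not\equiv0$ solve \eqref{modes} and be regular at the lower end. If $l=1$, then $v$ is constant. If $l\geq2$, then $|v|$ is increasing. If $l=0$, then $vv'<0$ up to the first zero of $v$.

The span of the fields of degrees $0$ and $1$ is transitive at the tip and wherever the solution of degree $0$ has $v'\neq0$. A Jacobi field that is regular at both ends has no components of degree $l\geq2$, so such fields form a space of dimension at most $n$.
\end{lem}

\begin{proof}
The first claims follow by integrating \eqref{modes}. If $cv(t)+\langle b,y\rangle$ vanishes with its gradient at a point, then $cv'=0$ there. So $c=0$, and then $b=0$. At the tip, the field of degree $0$ is nonzero and those of degree $1$ have independent gradients. For the last claim, multiply \eqref{modes} by $v$ and integrate.
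\end{proof}

We also use the Abel operators $\mathcal A_kf(C)=\int_C^\infty f(X)(X-C)^{m/2-1}k(X,C)\,dX$, for smooth $k$ and rapidly decaying $f$. By Fubini's theorem, $\mathcal A_1\mathcal A_k$ has kernel
$$(X-C)^{m-1}\int_0^1k(X,C+u(X-C))\,(u(1-u))^{m/2-1}du.$$
Hence, with a constant $c_m\neq0$,
\begin{equation}\label{abel}
\partial^m\mathcal A_1\mathcal A_kf(C)=c_mk(C,C)f(C)+\int_C^\infty k_1(X,C)f(X)\,dX .
\end{equation}
Here $k_1$ is a linear expression in the derivatives of $k$ of order at most $m$, with coefficients polynomial in $X-C$, and $k_1=0$ for $k=1$.

\section{Funnels}\label{s.funnel}

The singular end of our model is given by the following weights, which we call \emph{funnels}.

If $m\geq3$, take $\lambda$ smooth with $\lambda=m$ for large $t$, with $-\frac18\leq\lambda'\leq0$, and with $\lambda'=-\frac18$ near $-\infty$.

If $m=2$, fix a small $\alpha>0$, to be specified in Section \ref{s.model}, and let $\lambda>2$ solve
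$$\lambda'=-\tfrac14\beta E^2,\qquad E=\sqrt{\lambda^2-4},\qquad \beta=(1-\alpha)(1-E/\lambda).$$
Then $\beta$ is increasing in $t$, and $E/\lambda\leq1-\beta$. After a translation, $\lambda-2=e^{(\alpha-1)t}(1+o(1))$ as $t\to+\infty$, with all derivatives.

In both cases $\lambda\geq m$, $-\frac12\leq\lambda'\leq0$, all derivatives of $\lambda$ are bounded, and $\lambda/|t|$ has a positive limit at $-\infty$. In particular $\int_{-\infty}dt/\lambda=\infty$.

Along a leaf $\theta_a$ of a funnel we set
$$Q=\frac{\cot\theta}{p},\quad D=mQ-\lambda,\quad\omega=\lambda-(m-1)Q,\quad v=-\partial_a\theta_a,\quad b=-\Big(\log\frac vp\Big)'.$$

\begin{lem}\label{funnel}
Each leaf is defined for all $t>a$. It satisfies $p>0$, $\theta<\pi/2$, $v>0$ and $\lambda/m\leq Q\leq\lambda/(m-1)$. If $m\geq3$, then $b\leq\frac12$. If $m=2$, set $G=E^2/(4\lambda)$. Then $Z=D/2+G-b$ is positive and
\begin{equation}\label{Z}
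Z'\geq\tfrac3{64}(1-\beta)E^2+(2G-\lambda p^2-Z)Z.
\end{equation}
\end{lem}

\begin{proof}
At the tip, $D=0$ and $b=-\lambda'/\lambda$. Equations \eqref{profile} and \eqref{modes} give
\begin{gather}
p'=-(1+p^2)\omega p,\qquad Q'=\omega Q-1-p^2QD,\label{Q}\\
b'=b^2+2\omega b-(1+p^2)(\lambda b+\lambda').\notag
\end{gather}
Thus $D'+p^2(\lambda+D)D\geq\lambda^2/m-m-\lambda'-O(|D|)\geq-O(|D|)$, and $\omega'>0$ wherever $\omega=0$. So $D\geq0$ and $\omega>0$ persist. This proves all the claims that do not involve $v$, and shows that $\omega\leq\lambda/m$. It remains to bound $b$ from above, which keeps $v$ positive.

For $m\geq3$, at a point where $b=\frac12$ we have $b'\leq\frac38-\lambda(\frac12-\frac1m)<0$.

Let $m=2$, and put $U=Dp/\sqrt{1+p^2}$. Then
$$U'=\frac{p}{\sqrt{1+p^2}}\,\frac{(2+\beta)E^2}4-\frac{\lambda U}2-p^2(\lambda+D)U .$$
We compare $U$ with $U_0=cE^2/\lambda$, where $c=\frac34(2-2\beta)^{-1/2}$ is increasing. We have $U_0'\geq-c\beta E^2/2$. At a point where $U=U_0$,
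$$U'-U_0'<E^2\big(\tfrac34p-\tfrac c2(1-\beta)-cp^2\big)\leq0 .$$
Therefore $U<U_0$, and $p^2D^2=(1+p^2)U^2\leq\frac9{32}(1-\beta)E^2(1+p^2)$. A direct computation gives
$$Z'=(1-\beta)\Big(\frac{(1+p^2)E^2}4-G^2\Big)-\frac{p^2D^2}2+(2G-\lambda p^2-Z)Z .$$
Since $G^2\leq E^2/16$, this implies \eqref{Z}. At the tip $Z=(1-\beta)G>0$, so $Z$ stays positive.
\end{proof}

The function $z=\cos\theta$ satisfies $(\log z)'=-1/Q$. As $\int_{-\infty}dt/\lambda=\infty$, the leaves with axis $e$ foliate the region $\{\theta<\pi/2\}$. Normalize $z$ at a fixed level and let $a\to-\infty$. We obtain a positive solution $v_0$ of \eqref{modes} on the meridian, with $l=0$ and $0<-v_0'/v_0\leq m/\lambda$. It is tempered. From now on we count the meridian among the leaves.

\section{The hidden conformal class}\label{s.hidden}

Fix the metric $g$ of Theorem A. We need coordinates in which the gradient lines of $t$ join the two ends of the cylinder by almost the identity map.

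\begin{lem}\label{coords}
There are metrics $g_j$ on the cylinder, levels $t_j^-<t_j^+$, and level-preserving diffeomorphisms $\Phi_j$, with the following properties.
\begin{itemize}
\item[$i)$] The metric $e^{\mp2t}g_j$ extends smoothly over $p_\pm$, where it agrees with the Euclidean metric $e^{\mp2t}g_0$. The resulting conformal class on $S^n$ is a pull-back of $[g]$.
\item[$ii)$] $\Phi_j^*g_j=N_j^2dt^2+\gamma_{j,t}$. The coefficients $N_j$ and $\gamma_{j,t}$, their inverses and all their derivatives are bounded uniformly in $j$.
\item[$iii)$] Outside $t_j^-\leq t\leq t_j^+$, we have $g_j\to g_0$ and $\Phi_j\to id$ uniformly with all derivatives.
\end{itemize}
\end{lem}

\begin{proof}
After a diffeomorphism, $g=can$ at both poles. Then $\bar g=\cosh^2t\cdot g$ differs from $g_0$ by $O(e^{-|t|})$, with all derivatives. Following the gradient lines of $t$ from $+\infty$ to $-\infty$ defines a diffeomorphism $\psi$ of $S^m$, together with an isotopy from the identity to $\psi$. Let $\psi_s$, $0\leq s\leq1$, be an isotopy from the identity to $\psi^{-1}$.

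We can approximate $\psi_s$ in $C^\infty$, uniformly in $s$, by flows of time-dependent gradient fields; compare \cite{KMP}. Indeed, for the coordinate functions $x_i$ of $S^m$,
$$[\nabla x_i,\nabla f]=\nabla\big(\langle\nabla f,\nabla x_i\rangle+2x_if\big)-2f\nabla x_i,$$
and every vector field has the form $\sum f_i\nabla x_i$. By the commutator formula, a flow over a time $\delta$ therefore agrees up to $O(\delta^{3/2})$ with a product of a fixed number of gradient flows over times $O(\delta^{1/2})$. Concatenating these products and reparametrizing time gives the approximation.

Let $-\nabla f_s$ generate such an approximation, with $f_s=0$ for $s$ outside a compact subset of $(0,1)$. Replace the function $t$ by $t+\ell^{-1}f_s(x)$, where $s=-1-t/\ell$. As $\ell\to\infty$, this change of coordinates tends to the identity. The maps obtained by descending the new gradient lines through $-2\ell\leq t\leq-\ell$ converge to the flow of $-\nabla f_s$, and their $t$-derivatives tend to zero. Choose a diagonal sequence, and let $\Phi_j$ be given by the gradient lines, normalized at $t=+\infty$.
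\end{proof}

Let $w$ be a weight that is a funnel near $-\infty$, up to a translation and an additive constant. Let $K$ be a large constant. It will be fixed in Section \ref{s.descent} in terms of the bounds in $ii)$. We translate $g_j$ far downwards, so that $t_j^+\to-\infty$, and choose weights $w_j$, with $\lambda_j=w_j'$, such that
\begin{equation}\label{weights}
\begin{aligned}
&w_j=w&&\text{for }t\geq t_j^++2,\\
&\lambda_j'=K\lambda_j&&\text{for }t_j^--1\leq t\leq t_j^++1,\\
&\lambda_j=m+r^2,\quad r=e^{t-c_j},&&\text{for }t\leq t_j^--2 .
\end{aligned}
\end{equation}
We require that $\lambda_j$ increase for $t\leq t_j^++1$ and that $|\lambda_j^{(i)}|\leq C_{i,K}\lambda_j$. Since $\lambda(t)\to\infty$ as $t\to-\infty$, a large enough translation also ensures the following:
\begin{itemize}
\item $\lambda_j\to\infty$ uniformly on $[t_j^--2,t_j^++2]$;
\item $e^{-2t}g_j$ converges smoothly to the Euclidean metric near $p_+$;
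\item $r^2g_j$ converges smoothly to the Euclidean metric on compact subsets of $\R^n$, where $x\in\R^n$ is the coordinate centered at $p_-$ with $|x|=r$.
\end{itemize}
The metric $e^{2w_j/m}g_j$ is smooth at $p_-$. There it is a multiple of the metric $r^2g_j$ with weight $|x|^2/2$.

For uniform estimates we use
$$\hat g_j=\frac{\lambda_j^2r^2}{1+r^2}\,g_j,\qquad e^{2\hat w_j/m}\hat g_j=e^{2w_j/m}g_j .$$
On $\{t\leq-1\}\cup\{p_-\}$ these metrics have uniformly bounded geometry, and all derivatives of $\hat w_j$ are uniformly bounded. Where $\lambda_j$ is large, the curvature of $\hat g_j$ and the Hessian of $\hat w_j$ are $O(1/\lambda_j)$, while $|\nabla\hat w_j|$ is bounded below.

\section{Minimal discs}\label{s.discs}

Fix a large $T$ and an axis $e$. A compact embedded disc in $\{t\leq-T\}\cup\{p_-\}$, minimal for $(g_j,w_j)$ and with boundary in $\{t=-T\}$, is \emph{admissible} if:
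\begin{itemize}
\item[$a)$] its part in $-T-2\leq t\leq-T$ is a graph $\theta=\pi/2+u$ with $\|u\|_{C^{2,1/2}}<\eps_T$;
\item[$b)$] its second fundamental form with respect to $\hat g_j$ has norm less than $C_*$.
\end{itemize}
Here $C_*$ is a large constant depending only on $n$. The constant $\eps_T$ is so small that minimal graphs of this size over $-T-1\leq t\leq -T$ are determined by their boundaries. The \emph{boundary value} of the disc is $h=u(-T,\cdot)$.

\begin{prop}\label{discs}
Let $k\geq1$, and let $T$ be large depending on $k$. There is $r_0>0$ such that, for all large $j$, all axes and all $\|h\|_{C^{2,1/2}}<r_0$, there is a unique admissible disc $D_j(h)$ with boundary value $h$. It is strictly stable and depends smoothly on $h$. Moreover:
\begin{itemize}
\item[$i)$] All derivatives of the map $\mathcal S_j:h\mapsto u(-T-1,\cdot)\in C^{3,1/2}$ are bounded. Those of order at most $k$ are bounded uniformly in $j$.
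\item[$ii)$] If $h_j$ tends to a constant, then $D_j(h_j)$ converges on compact sets to the corresponding leaf. Jacobi fields with bounded boundary values subconverge to Jacobi fields on the leaf that are regular at its lower end.
\item[$iii)$] An $n$-dimensional space of Jacobi fields on $D_j(h)$ is transitive if its boundary values are $r_0$-close in $C^{2,1/2}$ to the span of the harmonics of degree at most one.
\end{itemize}
\end{prop}

The proof occupies the rest of this section. We often omit the index $j$.

\subsection{Limits}

By $b)$, a sequence of admissible discs has a subsequential limit, possibly after rescaling, which is a closed union of complete immersed minimal hypersurfaces. The maximum principle applies to such a set at any point where a function attains its maximum. Also, $\L t>0$ on every admissible disc away from $p_-$. So $t$ has no interior local maximum. The divergence theorem, applied to a function equal to $t$ far from $p_-$ and to $r^2$ near it, bounds the weighted area below a level in terms of the area of that level set.

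\begin{lem}\label{limit}
Admissible discs whose boundary values tend to a small constant converge on compact sets to the corresponding leaf, with multiplicity one.
\end{lem}

\begin{proof}
Let $M$ be a limit set, and let $H\subset S^m$ be an open hemisphere that misses $\partial M$. The compact leaves whose axis is the center of $H$ sweep out $(-\infty,-T]\times H$. Hence $M$ misses this region. If the constant is zero, $M$ therefore lies in the meridian.

Otherwise we may assume that $z=\cos\theta\geq z_0>0$ on $M$. Then $\L z\leq-z_0$. The function $\xi=\int_{-T}^tds/\lambda$ satisfies $\L\xi\leq2$, and $\L t=\lambda$. So $z+z_0\xi/4-\eps t$ attains its minimum on $\partial M$. Letting $\eps\to0$ shows that $\xi$ is bounded below on $M$, so $M$ is compact. Sweeping by compact leaves from both sides identifies $M$. The multiplicity is one by $a)$.
\end{proof}

Rescaling by $\lambda_j$ at points where $\lambda_j\to\infty$ produces \emph{translators}: minimal hypersurfaces of $\R^m\times\R\ni(X,t)$ for the weight $t$.

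\begin{lem}\label{pl}
Let $M$ be a closed union of complete translators. A linear function of $X$ has the same supremum on $M\cap\{t\leq s\}$ as on $M\cap\{t=s\}$. If the latter set is bounded, so is the former.
\end{lem}

\begin{proof}
We have $\L X=0$, $\L t=1$ and $2(m-1)\leq\L|X|^2\leq2m$. For the first claim, subtract $\eps(|X|^2-(2m+1)t)$ and use the maximum principle. For the second, $X$ is bounded by the first claim, and we may assume $s\leq-2$. The subsolution $|X|^2-2(m-1)t-\eps t^2$ attains its maximum at $t=s$. Letting $\eps\to0$ bounds $t$ from below.
\end{proof}

\subsection{Necks}

We work in the coordinates $\Phi_j$. Given a level $t_0$ and a scale $R\leq1$, dilate all variables by $1/R$ and put
$$A=R\lambda_j,\qquad\tau(t)=\int_t^{t_0}\frac{dt}A\qquad(t\text{ rescaled}).$$
A \emph{model} is a smooth flow $\Gamma(\tau)$, $0\leq\tau\leq\tau_1$, of closed hypersurfaces in an $m$-dimensional space form with metric $\gamma$, with normal velocity $-N_0^2H$ for a constant $N_0>0$. Models will range in a compact family. Let $l=m+10$. The \emph{error} of a model is the integral in $\tau$ of the $C^{l+3}$ distance between $(N,\gamma_t)$ and $(N_0,\gamma)$ near $\Gamma(\tau)$.

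\begin{lem}\label{neck}
There are positive constants $\eps_0,\eps_1,c,C$, independent of $K$, with the following property. Let $\eps<\eps_1$, and suppose that $A$ is large, depending on $\eps$ and $K$. Consider an admissible disc and a model with error at most $\eps$. Suppose that for $-c\leq\tau\leq0$ the disc is a graph over $\Gamma(0)$ with $C^1$ norm less than $\eps_0/4$, and that at $\tau=0$ the $H^l$ norm of this graph is at most $\eps$.

Then for $0\leq\tau\leq\tau_1$ the level sets of the disc are graphs $u$ over $\Gamma(\tau)$ with $\|u\|_{H^l}\leq C\eps$. They move with normal velocity $-N^2(H+\partial_\nu\log N)$, computed in $\gamma_t$, up to terms that are $O(1/A)$ in every spatial norm.

Suppose also that the Jacobi operator has a positive supersolution comparable to $e^{-\hat w/4}$. Then a Jacobi field bounded by $1$ for $-c\leq\tau\leq0$ solves the linearization of this flow up to $O(1/A)$. In $H^{l-3}$ it stays within $C\eps\|v\|+O(1/A)$ of the solution $v$ of the linearized model flow with the same initial value.
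\end{lem}

Constants implicit in $O(\cdot)$ may depend on $K$.

\begin{proof}
Extend $\Gamma(\tau)$ smoothly to a slightly larger interval, and take $c$ so small that the $C^1$ norm of the graph over it is less than $\eps_0/2$ for $\tau\leq0$. In tubular coordinates the equation of a graph $u(t,y)$ is
\begin{equation}\label{graph}
\M u:=a^{\mu\nu}(t,y,u,Du)\,u_{\mu\nu}+A(t)u_t=B(t,y,u,Du).
\end{equation}
Here $D$ includes $\partial_t$, the matrix $a$ is uniformly elliptic with $a^{tt}\leq1$, and $a$ and $B$ have bounded derivatives. Let $t_1$ be the lowest level down to which the disc is a graph with $|u|+|Du|<\eps_0$. We stop in any case five units below the level where $\tau=\tau_1$.

\emph{Step 1: derivative bounds.} Differentiate \eqref{graph}. Terms in which derivatives fall on $A$ are harmless, since $|A^{(i)}|\leq C_{i,K}A$ and the equation expresses $A\partial_tD^iu$ through derivatives of order at most $i+2$. For small $\eps_0$ we get $\M|Du|^2\geq c'|D^2u|^2-O(1)$.

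Bernstein's method now applies to
$$Z_2=(M\eps_0^2+|Du|^2)|D^2u|^2,\qquad Z_i=(M_i+|D^{i-1}u|^2)|D^iu|^2\quad(i\geq3).$$
For suitable constants $M$ and $M_i$, these satisfy $\M Z_i\geq c_i Z_i^2-O(1)$ where the lower derivatives are already bounded. The smallness required of $\eps_0$ involves only the dependence of $a$ on $Du$, so it is independent of $K$. As cutoffs we use a function of $\tau$ near the top and an increasing function of $t$ near the bottom. For both, $\M$ is bounded below, because $\M\tau=-1+O(1/A)$ and $A>0$. So all derivatives of $u$ are bounded for $\tau\geq-c/2$ and $t\geq t_1+1$. By \eqref{graph}, those containing a $t$-derivative are $O(1/A)$.

\emph{Step 2: the flow.} We have $Au_t=-u_\tau$. Dropping the other $t$-derivatives turns \eqref{graph} into the stated uniformly parabolic equation, up to $O(1/A)$. For the model metric, $u=0$ solves that equation. The energy estimate in $H^l$ and Gronwall's inequality give $\|u\|_{H^l}\leq C\eps$ for $\tau\geq0$ and $t\geq t_1+1$.

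\emph{Step 3: the lower end.} Let $t_2=t_1+2$ and $\tilde u=u-u(t_2,\cdot)$. As in Step 1, $\M\tilde u=O(1)$ and $\M|D\tilde u|^2\geq-O(1)$ on $[t_1,t_2]$. Compare with combinations of $\tau-\tau(t_2)$ and $\exp(-\frac12\int_{t_1}^tA)$. This gives
$$|\tilde u|+|D\tilde u|^2\leq O(1/A)+C\exp\Big(-\frac12\int_{t_1}^tA\Big).$$
Let $A\to\infty$, and rescale by $A$ about any point of level $t_1$. By $b)$ we obtain a union of translators. Its upper half is a single graph converging uniformly to a vertical hyperplane. By Lemma \ref{pl}, the limit is that hyperplane.

Hence $|\tilde u|+|D\tilde u|$ is as small as we wish on all of $[t_1,t_2]$. So $|u|+|Du|<\eps_0$ holds at $t_1$, and the disc is transverse to that level. Since $t$ has no local maximum, the graph continues below $t_1$. Thus $t_1$ is the level at which we agreed to stop.

\emph{Step 4: Jacobi fields.} The linearization of \eqref{graph} has the supersolutions $e^{C'\tau}$, for large $C'$, and $e^{-w/2}$. Let $M(t)$ be the supremum of the field at level $t$, and let $\Delta=w(t)-w(t-1)$. Then
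$$M(t)\leq e^{C'\tau}M(t_0)+e^{-\Delta/2}M(t-1).$$
The given supersolution, on the part of the disc below $t$, yields $M(t-1)\leq O(e^{\Delta/4})M(t)$. Since $\Delta$ is large, $M$ is bounded. Steps 1 and 2 now apply to the linear equation.
\end{proof}

\subsection{The descent}\label{s.descent}

In this subsection and the next we consider any sequence of admissible discs $D_j$ whose boundary values tend to $0$. We prove that, along a subsequence:
\begin{itemize}
\item[(A)] Condition $b)$ holds with $C_*/2$.
\item[(B)] For each $\delta=i/(8k)$, $1\leq i\leq4k$, the Jacobi operator $\mathcal J$ of $(\hat g_j,\hat w_j)$ has a supersolution $\phi$ with $\mathcal J\phi\leq-c\phi$ and $C^{-1}\leq e^{\delta\hat w}\phi\leq C$. The constants $c,C>0$ do not depend on $j$.
\item[(C)] If the boundary values of $n$-dimensional spaces $V_j$ of Jacobi fields converge to the harmonics of degree at most one, then $V_j$ is transitive for large $j$.
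\end{itemize}
Statements about $V_j$ below are used only for (C), after (A) and (B) have been proved.

A level is \emph{$\eta$-round of radius $R$} if, after dilation by $1/R$, two conditions hold. The level set is $\eta$-close in $H^l$ to a geodesic sphere of intrinsic radius $1$. The restriction of $V_j$ is $M\eta$-close in $H^{l-3}$ to the harmonics of degree at most one, where $M$ is a large constant. Geodesic spheres are taken in the round metric of $S^m$ or, for small $R$, in the flat metric obtained by freezing $\gamma_t$ at their center.

\medskip
\emph{Round steps.} Use as model the flow of a geodesic sphere, of intrinsic radius $R(\tau)$, until $\int N_0^2d\tau/R(\tau)^2=\ell_0$. In this normalized time, the linearized flow multiplies harmonics of degree $i$ at the rate $m-1-i(i+m-2)$. Degrees $i\leq1$ only change the sphere. Degrees $i\geq2$ decay at a rate at least $2$ relative to the radius, and at least $m+1$ relative to the degrees $i\leq1$.

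Apply Lemma \ref{neck}, and compare with the linearized flow. The difference is quadratic in $\eta$, apart from the metric error and $O(1/A)$. Choosing $\ell_0$, then $M$, and then a small $\eta_0$, we find that an $\eta$-round level with $\eta\leq\eta_0$ leads to an $\eta'$-round level with
\begin{equation}\label{rec}
\eta'\leq\eta/2+Ce+\eps(\min A),\qquad \eps(A)\to0\text{ as }A\to\infty .
\end{equation}
Here $e$ is the supremum of the metric error over the step. The intermediate levels are $C(\eta+e+\eps(\min A))$-round. Each step supplies the hypotheses of Lemma \ref{neck} for the next one, because the model flow is uniformly invertible on the degrees $i\leq1$.

We run steps until the first level $\bar t_j$ at which $R\lambda_j=A_0$, where $A_0$ is a large constant.

\medskip
\emph{Above $t_j^++1$.} By Lemma \ref{limit}, $D_j$ tends to the meridian. By (B), $V_j$ tends to the span of $v_0$ and the fields of degree one. So we can start at a fixed deep level, and $\bar t_j\to-\infty$. In this range $e\to0$, and the number of steps tends to infinity.

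Suppose that the level $t_0=t_j^++1$ is reached, with radius $R_j$. If $R_j^2\lambda_j(t_0)\geq1/K$, then this level is $o(1)$-round by \eqref{rec}, and we make one exceptional step, as follows.

\medskip
\emph{The exceptional step.} If $R_j\not\to0$, the interval $[t_j^-,t_0]$ has $\tau$-measure $o(1)$. We cross it with a round model, whose error is $o(1)$, and the roundness remains $o(1)$.

Suppose $R_j\to0$. On bounded $\tau$-intervals $R_j^2\lambda_j$ is bounded below, so $A\to\infty$. Take for $(N_0,\gamma)$ the metric frozen at the center of the sphere and at the level where $\tau=1$. By \eqref{weights}, $d\tau$ is a multiple of $e^{-Kt}dt$ on $[t_j^--1,t_0]$, in the unscaled variable. Below $t_j^-$ the metric is asymptotically constant. Hence on bounded $\tau$-intervals the error is at most $C/K+o(1)$. For each $\tau_0>0$ and large $K$, the same bound holds pointwise where $\tau\geq\tau_0$.

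The initial sphere is an ellipsoid for $\gamma$. By Lemma \ref{coords} $ii)$, it lies in a compact family that does not depend on $K$. Mean curvature flow shrinks a closed strictly convex hypersurface to a point, and the rescaled hypersurfaces converge smoothly to a round sphere \cite{Hui,GH}. We take this flow as model, until it is $\eta_0/4$-round. The corresponding space of linearized solutions is generated by translations and parabolic dilations, so it becomes round too. For large $K$, Lemma \ref{neck} leads to an $\eta_0$-round level.

\medskip
\emph{The remaining steps.} We now resume round steps. Below $t_j^-$ we have $e=o(1)$. A step that starts in $[t_j^-,t_0]$ has $R=o(1)$ and $R^2\lambda_j\leq C/K$, and it satisfies $e\leq CR^2\lambda_j+o(1)$. These errors are small and decrease geometrically. So \eqref{rec} applies down to $\bar t_j$. If there was an exceptional step with $R_j\to0$, it is followed by a number of steps that tends to infinity. In every case we conclude:
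\begin{equation}\label{asym}
\parbox{0.82\textwidth}{the first level at which $R\lambda_j=A\geq A_0$ is $(\eps'(A)+o(1))$-round, where $\eps'(A)\to0$ as $A\to\infty$.}
\end{equation}

\medskip
\emph{Transitivity above $\bar t_j$.} Suppose that a normalized $v\in V_j$ vanishes at a point together with its gradient. By Lemma \ref{neck}, the Laplacian of $v$ on the level set is $O(1/A)$ at that point. On a round level this is impossible: a nonzero affine function on a sphere has definite Hessian where it vanishes to second order.

In the exceptional step with $R_j\to 0$, the Hessian is still definite for $\tau\leq\tau_0$, where $\tau_0$ is small and independent of $K$. For $\tau\geq\tau_0$ and large $K$, it suffices to check that $v=\nabla v=0$ implies $v_\tau\neq0$ in the model.

Normalize $N_0=1$ and parametrize the model by its Gauss map. Translation fields are then independent of $\tau$. The dilation field is the support function plus $2\tau H$, and its $\tau$-derivative is $P=H+2\tau H_\tau$. The inequality $P>0$ is the strict form of Hamilton's Harnack inequality \cite{Ham2}. We recall the argument of \cite{And}. Let $\mathfrak r$ be the matrix of principal radii, and let $\mathcal Bf=tr(\mathfrak r^{-2}(\nabla^2f+f\,can))$. Then $H_\tau=\mathcal BH$ and $H_{\tau\tau}\geq\mathcal BH_\tau+2H_\tau^2/H$. So $P_\tau\geq\mathcal BP+2(H_\tau/H)P$, and $P$ remains positive. Thus $v_\tau=0$ forces $v$ to be a translation field, and then $v=\nabla v=0$ forces $v\equiv0$.

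We now fix $K$. On the compact part above the first step, transitivity follows from Lemma \ref{sturm}.

\subsection{The bottom}

Passing to a subsequence, we have two cases.

\medskip
\emph{Case 1: $\lambda_j(\bar t_j)\to\infty$.} Rescale by $\lambda_j(\bar t_j)$. By Lemma \ref{pl} and the area bound, the discs converge smoothly to a connected, properly embedded translator, with multiplicity one. By \eqref{asym} its level sets become round as $t\to\infty$, and they follow the shrinking spheres. Hence their radii are $(1+o(1))\sqrt{2(m-1)t}$, and their centers are $o(\sqrt t)$. The associated mean curvature flow therefore has the shrinking cylinder $S^{m-1}\times\R$ as its blowdown, with multiplicity one.

A translator with this property is the bowl soliton. This is proved in \cite{Her} for $m=2$ and in \cite{CHHW} for $m\geq3$. The bowl is rotationally symmetric and strictly convex \cite{AW}. It has $|II|\leq1$ and the positive Jacobi field $\langle\nu,\partial_t\rangle\sim t^{-1/2}$.

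\medskip
\emph{Case 2: $\lambda_j(\bar t_j)$ is bounded.} Now the discs converge in $\R^n$ to a minimal hypersurface $M$ for the weight $|x|^2/2$. Outside a ball it has one sheet. By \eqref{asym}, and since the level sets move with speed $O(1/\lambda)$, it lies within distance $O(1/|x|)$ of a round cone or a hyperplane.

The symmetric solutions $x_n=f(\varrho)$, where $\varrho$ is the distance to the axis, satisfy
$$\frac{f''}{1+f'^2}+\frac{m-1}\varrho f'=f-\varrho f',\qquad f(0)=a\geq0 .$$
Differentiating this equation in $\varrho$ and in $a$ shows that $f'\geq0$, $f''\geq0$ and $\partial_af\geq1$. The functions $f'$ and $f/\varrho$ are monotone in opposite directions, and they have a common limit $\kappa(a)$. Hence $\kappa$ is continuous, and the equation gives $f-\kappa\varrho\to0$. Integrating the equation over $[1,2]$ shows that $\kappa(a)\to\infty$ as $a\to\infty$.

So one of these graphs is asymptotic to $M$. The graphs of $f\pm c$, $c>0$, are strict barriers, and sliding them shows that $M$ is the graph of $f$. It has $|II|\leq|x|$ and the positive Jacobi field defined by $\partial_af$, which is bounded below.

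\medskip
\emph{Proof of} (A). The curvature in $\hat g_j$ is small in the necks. On the limits in both cases it is bounded by a dimensional constant.

\medskip
\emph{Proof of} (B). We have
$$\mathcal Je^{-\delta\hat w}\leq\big(-\delta(1-\delta)|\nabla\hat w|^2+|II|^2+O(1/\lambda_j)\big)e^{-\delta\hat w}.$$
If $T$ is large, this is a strict supersolution outside a fixed compact piece $M_1$ of the limit in Case 1 or 2. The positive Jacobi field of the limit decays more slowly than $e^{-\delta\hat w}$. So a multiple of it is smaller than $e^{-\delta\hat w}$ on $M_1$, and larger on the boundary of a bigger piece $M_2$. Perturb it to a strict supersolution on $M_2$ and transplant it to $D_j$. Its minimum with $e^{-\delta\hat w}$, extended by $e^{-\delta\hat w}$ outside $M_2$, is the required $\phi$. It is a supersolution in the barrier sense.

\medskip
\emph{Proof of} (C). Normalize $v_j\in V_j$ at the level $\bar t_j$. It is bounded below that level by (B), and on bounded rescaled regions above it by Lemma \ref{neck}. So it subconverges to a nonzero Jacobi field $v$ on the limit. By \eqref{asym}, the components of $v$ of degree at least two are negligible at infinity, compared with those of degree at most one.

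Lemma \ref{sturm} applies to the limit. For the bowl one replaces $\theta$ and $\sin\theta$ by the radius. The components of degree at most one are therefore bounded at infinity, while any nonzero component of higher degree is increasing. Hence $v$ has degree at most one. By Lemma \ref{sturm} again, $v$ and $\nabla v$ have no common zero. This proves (C).

\subsection{Proof of Proposition \ref{discs}}

The sequence above was arbitrary. So for small $r_0$ and large $j$, properties (A), (B) and $iii)$ hold, with uniform constants, for all admissible discs with $\|h\|<r_0$. By Lemma \ref{limit} and the Schauder estimates, $a)$ holds with $\eps_T/2$.

By (B) these discs are strictly stable. Hence the map that sends a disc to its boundary value is a local diffeomorphism. The curvature and area bounds, with the improved constants in $a)$ and $b)$, show that it is proper. So it is a covering of a ball. Over a fixed small nonzero constant it has exactly one point for large $j$, by Lemma \ref{limit} and the strict stability of the compact leaf. This proves existence and uniqueness. Part $ii)$ follows from Lemma \ref{limit} and (B).

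For $i)$ we let the weight depend on the order of the derivative, as in center manifold theory \cite{VG}. Write the nearby discs as graphs over $D_j(h)$, in the direction of $\theta$ near the boundary and normal for $\hat g_j$ further down. By (B) and local Schauder estimates, the Dirichlet problem for $\mathcal J$ is uniformly solvable in the H\"older spaces of functions that are $O(e^{-i\hat w/(8k)})$, $1\leq i\leq k$.

The $i$-th derivative $u^{(i)}$ of the graph with respect to $h$ solves $\mathcal Ju^{(i)}=\mathcal P_i$. Here $\mathcal P_i$ is a sum, with bounded coefficients, of products of the $2$-jets of lower derivatives whose orders add up to $i$. By induction, $u^{(i)}=O(e^{-i\hat w/(8k)})$ uniformly for $i\leq k$. For fixed $j$ the weight is bounded, and the argument applies to every $i$. \qed

\begin{cor}\label{smooth}
The leaves of a funnel with axes $\pm e$ form a smooth one-parameter family across the meridian. Its variation field there is a multiple of $v_0$.
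\end{cor}

\begin{proof}
Apply Proposition \ref{discs} to constant $h$. The value of a leaf at $-T-1$ is a $C^{k-1}$ function of its value at $-T$. So the Cauchy data of the leaves form a $C^{k-1}$ curve, at this level and hence at every level. The integer $k$ is arbitrary.
\end{proof}

\section{The singular model}\label{s.model}

A \emph{symmetric Zoll weight} is a weight $w(t)$ with the following properties:
\begin{itemize}
\item it is round on $[-1,1]$, and $t\lambda<0$ for $t\neq0$;
\item the metric is smooth at $p_+$, and at $p_-$ it is either smooth or a funnel;
\item the leaves close up at both ends and, as the axis varies, form a smooth Zoll family parametrized by $\RP^n$;
\item the variation field of degree $0$ has no zeros in $|t|\geq1$.
\end{itemize}
In the funnel case, $p_-$ is removed from the sphere and from the meridians. The round weight is a symmetric Zoll weight.

\begin{prop}\label{model}
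There is a symmetric Zoll weight that is a funnel near $p_-$.
\end{prop}

\subsection{Filling a pole}

Near a smooth pole, use Euclidean coordinates and a radial weight $\varphi_0$ vanishing at the origin. The leaves near the meridian are graphs $x_n=f(\varrho,s)$, where $s$ is an odd parameter. We use $(\varrho,s)$ as coordinates for other hypersurfaces of revolution, written as $s=s(\varrho)$. Their area is $\int\varrho^{m-1}L(\varrho,s,s')\,d\varrho$, with $L$ smooth up to $\varrho=0$.

Constants are extremals. So the terms of order $0$ and $1$ in $s'$ form a total derivative, which we subtract. Let $F$ be the resulting momentum. The equations become
\begin{equation}\label{ham}
s'=\mathsf H_\pi(\varrho,s,F/\varrho^{m-1}),\qquad F'=-\varrho^{m-1}\mathsf H_s(\varrho,s,F/\varrho^{m-1}),
\end{equation}
with $\mathsf H(\varrho,s,\pi)=O(\pi^2)$ smooth. The leaves are given by $F=0$. For $\varphi_0=0$ and $s=x_n$, the momentum $F$ is the flux of a catenoid.

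\begin{lem}\label{fill}
There is $k_0=k_0(n)$ with the following property. Let $\varphi_0$ be small in $C^{k_0}(B_4)$, and let $s=f(0,s)$. Let $\mathsf F$ be a smooth odd function, supported in $[-1,1]$ and small in $C^{k_0}$. Then there is a smooth radial function $\varphi$, supported in $\overline{B_1}$, such that the Cauchy data at $\varrho=2$ of the leaves of $\varphi_0+\varphi$ form the curve $F=\mathsf F(s)$. The function $\varphi$ depends smoothly on $(\varphi_0,\mathsf F)$, vanishes for $\mathsf F=0$, and is small in $C^4$.
\end{lem}

\begin{proof}
We regard radial and even functions as functions of the squared variable, and use the $C^i$ norms in that variable. Let $\mathcal D$ be the tame space of smooth functions on $[0,\infty)$ supported in $[0,1]$. Write $\varphi_0+\varphi=\Phi(|x|^2)$. Write the leaf through height $c$ as $x_n=cH(Y,C)$, where $Y=\varrho^2$ and $C=c^2$. Then $H(0,C)=1$, and
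$$2YH_{YY}+mH_Y=(1+4CYH_Y^2)\,\Phi'(Y+CH^2)(H-2YH_Y)-4(m-1)CYH_Y^3 .$$
If $\mathcal N$ denotes the right-hand side, this reads $H_Y=\frac12\int_0^1u^{m/2-1}\mathcal N(uY)\,du$. For small $\Phi$ this is a contraction. When it is differentiated, the highest derivative of $H$ has a small coefficient that does not depend on the order. By interpolation, $H$ is a smooth tame function of $\Phi$.

Let $\Theta(\varphi_0,\varphi)(s^2)$ be the area, in $\varrho\leq2$, of the new leaf that has the same boundary as the old leaf $s$, minus the area of the old leaf. Old leaves with $|s|\geq1$ miss $B_1$, so $\Theta\in\mathcal D$. The $s$-derivative of $\Theta$ is $|S^{m-1}|F$. So it suffices to invert $\varphi\mapsto\Theta$.

The derivative $D_\varphi\Theta$ is integration over the new leaves. Using $X=Y+CH^2$ as the variable, it equals $\mathcal A_k$ followed by the diffeomorphism $s^2\mapsto C$. The kernel $k$ is positive and tame. The operator $\partial^m\mathcal A_1$ is a tame automorphism of $\mathcal D$. By \eqref{abel}, inverting $D_\varphi\Theta$ amounts to solving a Volterra equation of the second kind with a smooth kernel. This has a unique solution in $\mathcal D$, and tame estimates follow by differentiating it and using Gronwall's inequality. The Nash--Moser inverse function theorem \cite[III.1.1.1]{Ham}, applied to $(\varphi_0,\varphi)\mapsto(\varphi_0,\Theta)$, completes the proof.
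\end{proof}

\subsection{Gluing}

Take a smooth symmetric Zoll weight. Normalize $s$ so that the leaf $s$ meets the axis at height $s$ near $p_+$. Near $p_-$ it then meets the axis at height $\kappa s+O(s^3)$, for some $\kappa>0$. For the round metric, $\kappa=1$.

Fix a small $\varrho_0$. Following solutions from $\varrho=\varrho_0$ near $p_-$ to $\varrho=\varrho_0$ near $p_+$ gives a symplectic map that fixes the leaves. Since $\varrho$ decreases on the second side, this map has the form
\begin{equation}\label{middle}
(s,F)\mapsto(s+O(F),-F+O(F^2)).
\end{equation}

Let $\varphi_-$ be a radial weight, smooth or a funnel at the origin, that vanishes for $|x|\geq1/5$. Dilate by $1/(\kappa\eps)$ at $p_-$ and by $1/\eps$ at $p_+$. The old weights become $O(\eps^2)$. At $p_-$, replace the old weight by $\varphi_-$ on $B_{1/4}$, and interpolate in $B_{1/2}\setminus B_{1/4}$. Follow the new leaves to $\varrho=2$ in the dilated coordinates at $p_+$.

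Suppose their Cauchy data there form a graph as in Lemma \ref{fill}. Then that lemma closes them all up smoothly. By Lemma \ref{sturm} and the covering argument of Section \ref{s.rev}, the result is a symmetric Zoll weight provided that two conditions hold:
\begin{itemize}
\item the variation field does not vanish in the two polar regions;
\item on the compact part between them, it is close to a multiple of the old one.
\end{itemize}

\subsection{The case $m\geq3$}

Outside $B_{1/5}$, the leaves of $\varphi_-$ are catenoids with a flux $F_-$ and an asymptotic height $y$. Assume that their variation fields are positive and that $y$ is a global parameter for them.

Put $s=\eps\hat s$, and $F=\kappa^m\eps^{m-1}\hat F$ at $p_-$, and $F=\eps^{m-1}\hat F$ at $p_+$. In the dilated variable, the two right-hand sides in \eqref{ham} are $O(\varrho^{1-m})$ and $O(\eps\varrho^{1-m})$, with all derivatives in $(\hat s,\hat F)$. These bounds are integrable at infinity. By dominated convergence and \eqref{middle}, the Cauchy data at $p_+$ converge smoothly, as $\eps\to0$, to those of the catenoids with asymptotic height $y$ and flux $-\kappa^mF_-(y)$. The convergence is uniform in $\varrho$, and $F/\eps\to0$. So both conditions on the variation field hold. The gluing therefore succeeds for small $\eps$ whenever
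\begin{equation}\label{small}
\kappa^m\|F_-\|_{C^{k_0}}\text{ is sufficiently small.}
\end{equation}

We first use this to make $\kappa$ small. Let $\kappa\leq1$ and $\varphi_-=\delta\varphi_1$, where $\varphi_1$ is smooth with $\varphi_1(0)=-1$, and $\delta$ is small and fixed. By the smooth dependence in Lemma \ref{fill}, the filling is $-\kappa^m\delta\varphi_1+O(\delta^2)+o(1)$.

For a small weight $\varphi$, the Jacobi field of the hyperplane that tends to $1$ solves $\Delta u=\varphi'(r)u/r$ to first order. So its length at the origin is
$$1+\Big(\frac1m+\frac1{m-2}\Big)\varphi(0)+O(\|\varphi\|^2).$$
Hence the new value of $\kappa$ is at most $(1-c\delta)\kappa$, with $c>0$ depending only on $m$. After finitely many repetitions, $\kappa$ is as small as we please.

Now let $\varphi_-$ be a funnel. Its leaves form a smooth family by Corollary \ref{smooth}, and its variation fields are positive. In the flat region, the normal component of the variation field has logarithmic $t$-derivative $1-b-\omega\geq-\frac12$, by Lemma \ref{funnel}. By continuity this also holds on the meridian. So the field is not $O(\varrho^{2-m})$, and $y$ has nonzero derivative. Thus $y$ is a global parameter, and $F_-$ is a fixed smooth function with compact support. Condition \eqref{small} holds for small $\kappa$, which proves Proposition \ref{model} for $m\geq3$.

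\subsection{The case $m=2$}

Here catenoids grow logarithmically, and we use this growth to make the data small in a single step. Fix $\alpha<1/(2k_0)$.

In Euclidean coordinates the funnel has a weight $\varphi$ with $r\varphi'=q=\lambda-2$, where $q=r^{\alpha-1}(1+o(1))$. Parametrize its leaves $x_n=f(\varrho,s)$ smoothly by an odd parameter $s\in\R$, equal to the height of the tip for $s\geq1$. The flux $F=\varrho e^\varphi f'/\sqrt{1+f'^2}$ satisfies
\begin{equation}\label{flux}
\frac{dF}{d\varrho}=\varrho e^\varphi\sqrt{1+f'^2}\,\frac{qf}{r^2}.
\end{equation}
So it has a smooth limit $F_\infty(s)$ as $\varrho\to\infty$, and $\partial_sf=F_\infty'(s)\log\varrho+O(1)$.

We claim that $F_\infty'>0$. The length of the variation field, in the metric $e^wg_0$, has logarithmic $t$-derivative $D/2-b=Z-G$. By \eqref{Z}, which passes to the meridian by continuity, $Z>0$. Since $G$ and $\lambda p^2$ are integrable at $+\infty$, \eqref{Z} also gives $1/Z=O(t)$. So the variation field is positive and unbounded, which proves the claim.

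For large $S$, replace $q$ by $q\,\xi(r/S)$, where $\xi$ is a cutoff equal to $1$ on $[0,\frac1{10}]$ and to $0$ beyond $\frac15$. Normalize the weight to vanish at infinity. Let $F(s)$ be the final flux, and let $y(s)=f(2S,s)$. On compact intervals of $s$ we have $F\to F_\infty$ smoothly as $S\to\infty$, and $\partial_sf=F'\log\varrho+O(1)$ uniformly for large $\varrho\leq2S$.

For large $s$, dilate by $1/s$. The weight is then $O(s^{\alpha-1}r^{\alpha-1})$, and one iteration of \eqref{flux} gives
\begin{gather*}
F(s)=s^\alpha\big(I(s/S)+o(1)\big),\qquad I(x)=\int_1^\infty u^{\alpha-2}\xi(xu)\,du,\\
f(\varrho,s)=s+F(s)\log(2+\varrho/s)+O(s^\alpha).
\end{gather*}
These hold as $s\to\infty$, uniformly in $S$, with all derivatives in $\log s$. Note that $I(x)\to1/(1-\alpha)$ and $xI'(x)\to0$ as $x\to0$.

Put $\varsigma=\operatorname{arcsinh}s$. We obtain constants $c,c_1>0$ such that, for large $S$:
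\begin{itemize}
\item $\partial_sf>0$ for $\varrho\leq2S$;
\item $\partial_\varsigma F\geq c$ for $|s|\leq c_1S$, and $\partial_\varsigma y\geq c_1S/2$ for $|s|\geq c_1S$;
\item $|\partial_\varsigma^iF|\leq C_iS^\alpha$ and $|\partial_\varsigma^iy|\leq C_iS$ for $|s|\leq S$.
\end{itemize}

Shrink this weight by the factor $S$, and glue it into the round metric with
$$2\log(1/\eps)=L=c_2S^{1-\alpha},$$
where $c_2$ is a small constant. At $\varrho=s=0$ we have $\mathsf H_\pi=\pi/\sqrt{1-\pi^2}$. Integrating \eqref{ham} and using \eqref{middle}, we find that the dilated Cauchy data at $p_+$ are
$$\hat s=\frac{y+F\,(L+\mathsf g(F/S))}S+O(\sqrt\eps),\qquad \hat F=-\frac FS+O(\sqrt\eps).$$
Here $\mathsf g$ is a fixed smooth function. The errors, with all derivatives, are smaller than any negative power of $S$.

For small $c_2$, the estimates above give $\partial_\varsigma\hat s\geq c'S^{-\alpha}$. Also $|\partial_\varsigma^i\hat s|\leq C_i$ and $|\partial_\varsigma^i\hat F|\leq C_iS^{\alpha-1}$. So the data form a graph $\hat F=\mathsf F(\hat s)$, with $\mathsf F$ supported in $[-1,1]$ and
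$$\|\mathsf F\|_{C^{k_0}}\leq CS^{2k_0\alpha-1}\to0 .$$

At intermediate radii, $L$ is replaced by a number between $0$ and $L$, and $\partial_\varsigma\hat s$ stays positive by the same estimates. On the compact middle part this number is $L/2+O(1)$, so $|\partial_\varsigma\hat F|=o(\partial_\varsigma\hat s)$. Both conditions on the variation field hold. This completes the proof of Proposition \ref{model}. \qed

\section{The Funk transform}\label{s.funk}

From now on, $w$ is the weight of Proposition \ref{model} and $\{\Sigma_\sigma\}$ is its Zoll family. Let $\F f(\sigma)=\int_{\Sigma_\sigma}f\,e^wdA$, and let $\F^*$ be its formal adjoint for rotation invariant measures. Let $\chi$ be a smooth function of $t$ that vanishes near $p_-$ and equals $1$ for $t\geq-1$.

\subsection{The normal operator}

Let $B$ be the blow-up of $\RP^n\times\RP^n$ along the diagonal. We use the following result from \cite[Theorem 6.1, Propositions 8.1 and 8.2]{AMN}. For $k\in C^\infty(B)$, the operator $L(k)$ with kernel $k/\mathrm{dist}$ is pseudodifferential of order $1-n$, and it satisfies tame estimates in $k$. Here the distance is smoothed away from the diagonal. If $L(k_0)$ is elliptic and invertible, then so is $L(k)$ for $k$ close to $k_0$ in $C^{3n+1}$, and
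\begin{equation}\label{inverse}
\|f\|_{H^q}\leq C_q\big(\|L(k)f\|_{H^{q+n-1}}+\|k\|_{C^{3n+q}}\|L(k)f\|_{H^{n-1}}\big).
\end{equation}

\begin{lem}\label{normal}
The operator $\F\chi^2\F^*$ is elliptic and has the form $L(k_0)$. For families and metrics that are close to the given ones near $\operatorname{supp}\chi$, it has the form $L(k)$, where $k$ is a smooth tame function of these data.
\end{lem}

\begin{proof}
Locally in $\sigma$, let $I(x,\sigma)$ be a defining function of $\Sigma_\sigma$. The kernel is
$$\int\delta(I(x,\sigma))\,\delta(I(x,\sigma'))\,a(x,\sigma)a(x,\sigma')\chi^2(x)\,dx,\qquad a>0 .$$
Distinct members of the family are transverse, so the kernel is smooth off the diagonal. For $\sigma'=\exp_\sigma(u\vartheta)$ with $|\vartheta|=1$, write $I(x,\sigma')=I(x,\sigma)+uI_1$. The product of the delta functions is then $|u|^{-1}\delta(I)\delta(I_1)$.

By transitivity, $x\mapsto(I,I_1)$ is a submersion along its zero set, also at $u=0$. This is an open condition on $\operatorname{supp}\chi$. Using $I$ and $I_1$ as coordinates shows that $k$ is smooth on $B$. It is obtained from the data by differentiation, composition, inversion of diffeomorphisms and integration, all of which are smooth tame \cite[II.2]{Ham}.

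The leading part of the kernel is a positive superposition of the distributions $\delta(\langle\partial_\sigma I(x,\sigma),\cdot\rangle)$, $x\in\Sigma_\sigma$. Taking Fourier transforms, the principal symbol at a covector $\eta$ is $|\eta|^{1-n}$ times a sum, with positive coefficients, of the values $\chi^2(x)$ at the points where $\partial_\sigma I$ is parallel to $\eta$.

There is always such a point in $\{t\geq-1\}$. This is clear for the equators contained in $|t|\leq1$. On the other leaves, $\partial_\sigma I$ is proportional to $(v(t),y)$, where $v$ is the variation field of degree $0$. This field has a zero in $(-1,1)$ and tends to infinity at the upper end. So every direction occurs, up to sign.
\end{proof}

\subsection{Injectivity of the dual transform}

\begin{prop}\label{inj}
The cutoff $\chi$ can be chosen so that $\F\chi^2\F^*$ is invertible.
\end{prop}

\begin{proof}
The operator is self-adjoint and elliptic. Its kernel is finite-dimensional and consists of the smooth functions $\mu$ with $\chi\F^*\mu=0$. It decreases as the support of $\chi$ grows. So it suffices to show that $\F^*\mu=0$ on the whole cylinder implies $\mu=0$.

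As in Cormack's method \cite{Cor}, we separate variables. We may assume that $\mu=\mu(s)Y(e)$, where $e\in S^m$ is the axis and $Y$ is a harmonic of degree $l$. Near the meridian, $\mu(s)$ is smooth and has the parity of $l$. Absorb the density of the measure into $\mu$. Let $C_l$ be the Gegenbauer polynomial of $S^m$. By the Funk--Hecke formula, for every $t$,
\begin{equation}\label{dual}
\int\mu(s)\,C_l(z)(1-z^2)^{\frac{m-2}2}J\,ds=0,\qquad z=\cos\theta,\quad J=\sin\theta\sqrt{1+p^2}.
\end{equation}
The integral is over those $s>0$ whose leaf meets the level $t$.

Put $M_i=\int_0^1z^iC_l(z)(1-z^2)^{(m-2)/2}dz$ for $i\equiv l\pmod2$. By Rodrigues' formula, $M_i=0$ for $i<l$ and $M_i>0$ for $i\geq l$. Suppose that $\mu$ vanishes to a finite order $i$ at $s=0$.

\emph{The upper end.} As $t\to+\infty$ the geometry becomes Euclidean. So $J\to1$, and $z$ is asymptotically proportional to $s$. Equation \eqref{dual} gives $M_i=0$, and hence $i<l$.

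\emph{The lower end.} Let $s(t)$ be the parameter of the leaf whose tip has level $t$. We claim that, as $t\to-\infty$,
\begin{equation}\label{linear}
z(t,s)=(1+o(1))\,s/s(t)\quad\text{uniformly for }0<s\leq s(t).
\end{equation}
Fix a deep level $t_*$. Below it, the interval $\frac34\lambda\leq(m-1)Q_0\leq\lambda$ is forward invariant for the equation $Q_0'=(\lambda-(m-1)Q_0)Q_0-1$. So there is a solution $Q_0$ in this interval on $(-\infty,t_*]$. By \eqref{Q} and Lemma \ref{funnel},
$$|Q-Q_0|'\leq-\tfrac14\lambda|Q-Q_0|+m\cot^2\theta .$$

Fix a small $\theta_0$. Multiply this inequality by $\lambda^{-3}$, and integrate from the level $t_1$ where $\theta=\theta_0$ to $t_*$. Using $dt=Q|dz|/z$, we get
$$\int_{t_1}^{t_*}\Big|\frac1Q-\frac1{Q_0}\Big|dt\leq C\lambda(t_1)^{-2}+C_{\theta_0}\int\lambda^{-2}z\,|dz|.$$
The right-hand side tends to zero as $s\to0$. The part of the leaf with $\theta\leq\theta_0$ contributes at most $C\int dt/Q=O(\theta_0^2)$. Since $(\log z)'=-1/Q$, it follows that $z(t,s)=(1+o(1))\,s\,c(t)$ as $s\to0$, uniformly in $t\leq t_*$, for some function $c$. Evaluating at $s=s(t)$ gives \eqref{linear}.

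Moreover $p\sin\theta=z/Q\leq m/\lambda$, so $J-\sqrt{1-z^2}\to0$. Write $\sqrt{1-z^2}=1-\sum_{\nu\geq1}a_\nu z^{2\nu}$, where $a_\nu>0$. Then \eqref{dual} gives $M_i=\sum a_\nu M_{i+2\nu}>0$. This contradicts $i<l$.

\emph{Conclusion.} Thus $\mu$ vanishes to infinite order at $s=0$. Parametrize the leaves by the level $X\in(0,\infty)$ of their upper tip. For $t>0$, equation \eqref{dual} reads $\mathcal A_k\tilde\mu(t)=0$. Here $\tilde\mu$ is $\mu$ times a Jacobian, and it decays faster than every exponential.

Fix $t_0>0$ and consider $X\geq t\geq t_0$. The kernel is $(1-e^{2(t-X)})^{(m-2)/2}$ times a smooth function of $(e^{t-X},e^{-t})$, because the metric is smooth at $p_+$. So all derivatives of $k$ are bounded, and $|k(t,t)|$ is bounded below. By \eqref{abel},
$$|\tilde\mu(t)|\leq C\int_t^\infty e^{X-t}|\tilde\mu(X)|\,dX .$$
Gronwall's inequality and the decay of $\tilde\mu$ give $\tilde\mu=0$.
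\end{proof}

We fix such a $\chi$.

\section{The area function and its tameness}\label{s.tame}

Consider the metrics $g_j$ of Section \ref{s.hidden} with the weights $w_j+\chi f$, where $f\in C^\infty(S^n)$ is small. Fix $\zeta(t)\geq0$, supported in $(-1,1)$, with $\zeta(0)>0$. Every $\Sigma_\sigma$ meets the level $0$.

For each $\sigma$ we look for a sphere that is minimal outside $\operatorname{supp}\zeta$ and that, near $\operatorname{supp}\zeta$, is a normal graph $u$ over $\Sigma_\sigma$ with
\begin{equation}\label{ls}
\mathcal H(u)\in\zeta V_\sigma,\qquad\int_{\Sigma_\sigma}\zeta uv=0\quad\text{for all }v\in V_\sigma .
\end{equation}
Here $\mathcal H$ is the Euler--Lagrange operator of the weighted area. Both $\mathcal H$ and the integral are taken with respect to the weighted area element of $\Sigma_\sigma$.

\begin{lem}\label{family}
Given $k$, there is $\delta>0$ such that, for large $j$ and $\|f\|_{C^4}<\delta$, this problem has a smooth family of embedded solutions $\Sigma^j_\sigma(f)$ with the following properties.
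\begin{itemize}
\item[$i)$] Near $\operatorname{supp}\chi$, the family and the functions $\mathcal H$ are smooth tame in $f$, with losses of derivatives that depend only on $n$. The constants in the estimates of order at most $k$ are independent of $j$.
\item[$ii)$] For $f=0$, as $j\to\infty$, the family tends to $\{\Sigma_\sigma\}$ near $\operatorname{supp}\chi$ and $\mathcal H\to0$, both in $C^{k-1}$.
\item[$iii)$] If $j$ is large and $\|f\|_{C^8}$ is less than a constant independent of $j$, the family is Zoll.
\end{itemize}
\end{lem}

\begin{proof}
We may assume $k\geq8$. Take $T$ and $r_0$ from Proposition \ref{discs}, applied with $k+3$, and with $\operatorname{supp}\chi\subset\{t>-T+1\}$.

\emph{Existence.} Suppose first that $\sigma$ stays outside a fixed neighborhood of the meridians. Then $\Sigma_\sigma$ ranges in a compact family of closed hypersurfaces, near which $g_j\to g_0$. By Lemma \ref{sturm}, the kernel of the Jacobi operator is $V_\sigma$. So the linearization of \eqref{ls} is invertible, and the implicit function theorem in $C^{2,1/2}$ applies.

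Now suppose that $\Sigma_\sigma$ has boundary value less than $r_0/2$ at the level $-T$. We solve \eqref{ls} on $\Sigma_\sigma\cap\{t\geq-T-1\}$. Near the boundary we use graphs $\theta=\pi/2+u$, and we impose
$$u(-T-1,\cdot)=\mathcal S_j\big(u(-T,\cdot)\big).$$
A small solution agrees on $-T-1\leq t\leq-T$ with the corresponding disc $D_j$. So it closes up to an embedded sphere.

By Proposition \ref{discs} $ii)$, $\Sigma_\sigma$ solves this problem for $f=0$ up to an error that tends to zero. The linearization has index zero, since $D\mathcal S_j$ is compact. We claim that it is uniformly invertible for large $j$. Otherwise, the Schauder estimates and Proposition \ref{discs} $ii)$ give a nonzero field $u$ on some $\Sigma_\sigma$ that is regular at both ends, is orthogonal to $\zeta V_\sigma$, and is mapped into $\zeta V_\sigma$ by the Jacobi operator. Integration by parts against $V_\sigma$ shows that $u$ is a Jacobi field. By Lemma \ref{sturm}, $u\in V_\sigma$, and so $u=0$. This contradiction proves the claim.

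The implicit function theorem now applies, uniformly in $j$. By local uniqueness, and the uniqueness in Proposition \ref{discs}, the solutions agree where the constructions overlap.

\emph{Tameness.} We treat spatial derivatives as derivatives in parameters, following \cite{Ang}. Pull the problem back by a finite-dimensional family of diffeomorphisms of the domain. We choose them supported in $\{t>-T\}$, with generators spanning the tangent spaces near $\operatorname{supp}\chi$. This does not affect the boundary condition. Together with $\sigma$, they form a finite-dimensional parameter $\xi$, and the problem takes the form $\mathcal N(\xi,U)=0$ in fixed Banach spaces.

Put $M_a=1+\|f\|_{C^{a+4}}$. The $i$-th derivative of $\mathcal N$ in $(\xi,U)$ is bounded by $C_iM_{i-1}$. By interpolation, $M_aM_b\leq CM_{a+b}$. Differentiating the equation $i$ times and inverting $D_U\mathcal N$, we obtain by induction
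$$\|\partial_\xi^iU\|\leq C_iM_{i-1}.$$
Derivatives in $f$ are handled in the same way, by adding the coefficients of $f+\sum a_\nu f_\nu$ to $\xi$. By Proposition \ref{discs} $i)$, the constants are finite for every $i$, and uniform in $j$ in the required range. This proves $i)$. Part $ii)$ follows by interpolation.

\emph{The Zoll property.} The variation fields are transitive on $\{t\geq-T\}$, because the family is close to $\{\Sigma_\sigma\}$ there. The same holds on the whole hypersurface when $\sigma$ is away from the meridians. On the discs $D_j$ they are transitive by Proposition \ref{discs} $iii)$. So the Gauss map is a covering. Over a point of level $0$ it is close to a diffeomorphism, so it has one sheet.
\end{proof}

Let $\Theta_j(f)\in C^\infty(\RP^n)$ be the weighted area of $\Sigma^j_\sigma(f)$, minus its mean value. Let $\F_{j,f}$ be the weighted Funk transform of this family.

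\begin{lem}\label{area}
If $\Theta_j(f)=0$, with $f$ small in $C^8$ and $j$ large, then every $\Sigma_\sigma^j(f)$ is minimal. Moreover, $D\Theta_j(f)\dot f=\F_{j,f}(\chi\dot f)$ modulo constants.
\end{lem}

\begin{proof}
By the first variation formula, the derivative of $\Theta_j(f)$ in $\sigma$ is the pairing of $\mathcal H\in\zeta V_\sigma$ with the variation fields of the family. These fields are close to $V_\sigma$, so the pairing is nondegenerate. This proves the first claim.

When $f$ varies, the variation of $u$ is orthogonal to $\zeta V_\sigma$, and hence to $\mathcal H$. So only the variation of the weight contributes to $D\Theta_j$.
\end{proof}

\section{Proofs of the Main Theorems}\label{s.proofs}

\subsection{Proof of Theorem A}

We use the following form of the Nash--Moser theorem, due to Saint Raymond \cite{SR}. Let $\Theta$ be a twice differentiable map between spaces of smooth functions with smoothing operators, defined for $\|f\|_{3d}<\delta$. Suppose that $D\Theta(f)$ has a right inverse $\mathcal R(f)$ and that, for all $s\geq d$,
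\begin{gather*}
\|\Theta(f)\|_s\leq C_s(1+\|f\|_{s+d}),\qquad
\|\mathcal R(f)b\|_s\leq C_s\big(\|b\|_{s+d}+\|f\|_{s+d}\|b\|_{2d}\big),\\
\|D\Theta(f)u\|_{2d}\leq C_1\|u\|_{3d},\qquad\|D^2\Theta(f)(u,v)\|_{2d}\leq C_2\|u\|_{3d}\|v\|_{3d}.
\end{gather*}
There is an integer $s_0$, depending only on $d$, with the following property. If $\|\Theta(0)\|_{2d}$ is small in terms of $\delta$ and the constants $C_s$, $s\leq s_0$, then $\Theta$ has a smooth zero with $\|f\|_{3d}\leq\delta$.

Apply this to $\Theta_j$. By Lemmas \ref{normal} and \ref{family} and Proposition \ref{inj}, the operator $\F_{j,f}\chi^2\F_{j,f}^*$ is invertible for large $j$ and small $f$. By Lemma \ref{area},
$$\mathcal R(f)=\chi\F_{j,f}^*\big(\F_{j,f}\chi^2\F_{j,f}^*\big)^{-1}$$
is a right inverse of $D\Theta_j(f)$. The required estimates follow from Lemma \ref{family} $i)$ and \eqref{inverse}, with $d$ depending only on $n$. To estimate $\Theta_j$ itself, we use that its differential in $\sigma$ is an integral over $\operatorname{supp}\zeta$.

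Choose $k$ in Lemma \ref{family} large in terms of $d$ and $s_0$, and then choose $\delta$ small. The constants $C_s$, $s\leq s_0$, are independent of $j$. By Lemma \ref{family} $ii)$, $\|\Theta_j(0)\|_{2d}\to0$. So for large $j$ there is a small smooth $f$ with $\Theta_j(f)=0$.

By Lemmas \ref{family} $iii)$ and \ref{area}, the smooth metric $e^{2(w_j+\chi f)/m}g_j$ on $S^n$ has a Zoll family of minimal spheres. By Lemma \ref{coords}, it is conformal to a pull-back of $g$. Pushing it forward and scaling gives $g_*=e^{2\rho}g\in\Z'$. \qed

\subsection{Proof of Theorem B}

Fix $j$ and $f$ as above, and undo the diffeomorphism and the scaling. Consider the linearization of \eqref{ls} on the closed hypersurfaces $\Sigma^j_\sigma(f)$. It has index zero. An element of its kernel solves the homogeneous problem in the proof of Lemma \ref{family}, so it vanishes on the domain of that problem. By strict stability of the discs it vanishes everywhere.

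Hence \eqref{ls} can be solved for every metric $g_*+h$ near $g_*$. By the argument of Lemma \ref{family}, the solutions form a Zoll family that is smooth tame in $h$. Let $\Lambda(h)$ be its area function minus the constant area for $g_*$. As in Lemma \ref{area}, the zeros of $\Lambda$ belong to $\Z'$ after the scaling, and
$$D\Lambda(h)\dot h=\frac12\int_{\Sigma_\sigma}tr_{\Sigma_\sigma}\dot h\,dA .$$
With $\F$ the Funk transform of this family, a right inverse of $D\Lambda(h)$ is
$$b\mapsto\frac2m\Big(\chi^2\F^*(\F\chi^2\F^*)^{-1}b\Big)(g_*+h).$$
It is smooth tame by Lemma \ref{normal}, \eqref{inverse} and \cite[II.3.1.1]{Ham}.

By \cite[Theorem 5.1]{AMN}, a smooth tame map $\Lambda$ with $\Lambda(0)=0$ and a smooth tame right inverse of its derivative admits a smooth map from a neighborhood of $0$ in $\ker D\Lambda(0)$ to $\Lambda^{-1}(0)$ that fixes $0$ and has the inclusion as its derivative there. This gives the statement for tensors. Our right inverse is conformal, so the same theorem applies to $\Lambda$ restricted to the metrics $e^{2u}g_*$. This gives the statement for functions.

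Finally, for any $u\in C^\infty(S^n)$, the function $u-\chi^2\F^*(\F\chi^2\F^*)^{-1}\F u$ belongs to $\mathcal K$ and agrees with $u$ on a fixed neighborhood of $p_-$. So $\mathcal K$ is infinite-dimensional. \qed

\end{document}
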